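\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The superconformal index at large $N$\\ and the dominance of AdS$_5\times S^5$ black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

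\begin{document}
\maketitle

\begin{abstract}
Large $N$ derivations of the entropy of BPS black holes in AdS$_5\times S^5$ at finite chemical potentials evaluate one contribution to the superconformal index and assume that it dominates. We remove this assumption for large black holes. In an open region of small but fixed angular chemical potentials, whose ratio may be real or complex, we determine the full index of $\cN=4$ $\mathrm{SU}(N)$ SYM up to a relative error exponentially small in $N$. Its logarithm consists of the black hole term of order $N^2$, of $\log N$, and of an explicit constant. For non-real ratio we obtain a finer formula at finite $N$, in which the index factorizes into two copies of itself at modular transformed chemical potentials. We also control the inverse Laplace transform, and prove that the coefficients of the index grow with the Bekenstein-Hawking entropy in an open set of charges of order $N^2$.
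\end{abstract}

\tableofcontents

\section{Introduction}

The BPS black holes of AdS$_5\times S^5$ \cite{GR,KLR} carry three electric charges $Q_I$ and two angular momenta $J_i$. Their microstates should be counted by the superconformal index $\cI_N$ \cite{Rom,KMMR} of $\cN=4$ $\mathrm{SU}(N)$ super-Yang-Mills (SYM), and much evidence for this has accumulated since \cite{CCMM,CKKN,BM}. The comparison goes through the entropy function \cite{HHZ}
\be\label{HHZ}
\cS=N^2\cF-2\pi i\Big(\sum_{I=1}^3\Delta_IQ_I+\tau J_1+\sigma J_2\Big)\,,\qquad \cF=-\pi i\,\frac{\Delta_1\Delta_2\Delta_3}{\tau\sigma}\,,
\ee
with $\Delta_1+\Delta_2+\Delta_3=\tau+\sigma-1$, whose critical value is the entropy. The task in field theory is to show that $\log\cI_N\simeq N^2\cF$.

Benini, Colombo, Soltani, Zaffaroni and Zhang \cite{BCSZZ} studied this problem for unequal angular momenta. For rational $\sigma/\tau$, they found one term in the Bethe Ansatz expansion of the index whose logarithm is $N^2\cF+\cO(N\log N)$. They conjectured that it gives the asymptotics of the index at chemical potentials corresponding to large enough charges.

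Individual contributions are now much better understood. Other Bethe solutions were evaluated in \cite{ABMM,Colombo}, and large $N$ saddles of the matrix integral were constructed in \cite{CM,CJKL}. For $\tau=\sigma$, Mamroud \cite{Mamroud} computed the contribution of the basic Bethe solution to all orders in $1/N$. Dominance, however, has remained an assumption, including in the recent work \cite{EFK}. The Bethe equations have continuous families of solutions \cite{AHL} and no classification is known. Moreover, for $\tau\neq\sigma$ some terms of the expansion exceed the black hole term by factors exponential in $N^2$ \cite{AMNW}, so that cancellations are needed.

The full index has been controlled in a different limit, the Cardy-like limit $\tau,\sigma\to0$ at fixed $N$ \cite{CKKN,Honda,Ardehali}. There the integral reduces to a Chern-Simons matrix model, and $\cI_N\simeq Ne^{(N^2-1)\cF}$ with exponential accuracy \cite{GHLP,CK,AM,AH}. These estimates are not uniform in $N$. They do not cover the supergravity limit, in which $N\to\infty$ while the size of the black hole in AdS units is held fixed.

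In this paper we evaluate the full index with errors that are uniform in $N$. Let $\ve$ be the common scale of $\tau$ and $\sigma$. In an open region specified in Section~\ref{sec:index}, where $\ve$ lies below a threshold \emph{independent of $N$}, we prove that
\be\label{main}
\boxed{\;\cI_N=N\,\cG\,e^{N^2\cF}\,\Big[1+\cO\big(e^{-cN/\ve}\big)\Big]\;}
\ee
with $c>0$ and
\be\label{G}
\cG=\frac{e^{-\frac{\pi i}{12}\left(\frac\tau\sigma+\frac\sigma\tau\right)}}{\kappa\,\sqrt{-i\tau\sigma}}\;\prod_{\omega=\tau,\sigma}\;\prod_{\ell=1}^\infty\frac{1-e^{-2\pi i\ell/\omega}}{\prod_{I=1}^3\big(1-e^{2\pi i\ell\Delta_I/\omega}\big)}\,.
\ee
Here $\kappa$ is the index of the $\mathrm U(1)$ theory. In this region, \eqref{main} proves the asymptotics conjectured in \cite{BCSZZ} for $\cN=4$ SYM. It holds for rational, irrational and complex $\sigma/\tau$, and it replaces the error $\cO(N\log N)$ with an exponentially small one. At $\tau=\sigma$, the right-hand side coincides with the single Bethe contribution computed in \cite{Mamroud}.

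We obtain two further results. The first is the factorization formula \eqref{factor}, whose error $e^{-cN/\ve^2}$ is far below the wrapped D3-brane effects of \cite{ABMM}. The second is the asymptotic formula \eqref{micro} for the coefficients of the index. It gives the Bekenstein-Hawking entropy with no assumption about the saddles of either the gauge integral or the inverse Laplace transform. We do not compute the threshold for $\ve$, and we do not treat small black holes or the quiver theories also considered in \cite{BCSZZ}.

Two ingredients come from earlier work: the splitting of the integrand into a $\tau$-periodic and a $\sigma$-periodic factor \cite{CJKL}, and the role of the level-$N$ Chern-Simons integral \cite{GHLP,AM}. The difficulty to overcome is the following. An estimate by absolute values on the real contour loses a factor $e^{\cO(N^2)}$, while moving one eigenvalue away from the others costs only $e^{-\cO(N)}$. Hence the cancellations must be tracked in the discarded terms too. We write those terms as sums of determinants for which Hadamard's inequality is sharp at order $N^2$.

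Section~\ref{sec:index} derives \eqref{main}, and Section~\ref{sec:entropy} extracts the entropy. The estimates on the terms discarded in those two sections are proven in Appendices~\ref{app:A} and \ref{app:B}, respectively.

\section{The full index of $\cN=4$ SYM}\label{sec:index}

Set $p=e^{2\pi i\tau}$, $q=e^{2\pi i\sigma}$ and $y_I=e^{2\pi i\Delta_I}$, so that $y_1y_2y_3=pq$. The index is the trace over BPS states
\be\label{trace}
\cI_N=\Tr\,(-1)^F\,p^{J_1+Q_3}\,q^{J_2+Q_3}\,y_1^{Q_1-Q_3}\,y_2^{Q_2-Q_3}\,.
\ee
For $|p|,|q|,|y_I|<1$ it has the integral representation \cite{KMMR}
\be\label{integral}
\kappa\,\cI_N=\int_{\mathrm U(N)}\!dg\,\exp\sum_{\ell\geq1}\frac{\iota_\ell}{\ell}\,|\Tr g^\ell|^2=\frac{\kappa^N}{N!}\int_{(\bR/\bZ)^N}\!d^Nu\,\prod_{i<j}W(u_{ij})\,,
\ee
where $dg$ is the normalized Haar measure, $u_{ij}=u_i-u_j$, and
\be
1-\iota_\ell=\frac{\prod_I(1-y_I^\ell)}{(1-p^\ell)(1-q^\ell)}\,,\qquad W(u)=\prod_\pm\frac{\prod_I\Gamma(\Delta_I\pm u)}{\Gamma(\pm u)}\,.
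\ee
We use the Pochhammer symbol $(z;q)_\infty=\prod_{j\geq0}(1-zq^j)$ and the elliptic gamma function
\be
\Gamma(u)\equiv\Gamma(u;\tau,\sigma)=\prod_{j,k\geq0}\frac{1-p^{j+1}q^{k+1}e^{-2\pi iu}}{1-p^jq^ke^{2\pi iu}}\,.
\ee
The $\mathrm U(1)$ index is $\kappa=(p;p)_\infty(q;q)_\infty\prod_I\Gamma(\Delta_I)=\exp\sum_\ell\iota_\ell/\ell$.

As in \cite{CJKL}, we parametrize the electric potentials by real numbers $\delta_I,w_I$:
\be\label{param}
\tau=\ve\tau_0\,,\qquad\sigma=\ve\sigma_0\,,\qquad\Delta_I=-\delta_I+w_I(\tau+\sigma)\,,\qquad\sum_I\delta_I=\sum_Iw_I=1\,.
\ee
Let $\cK$ be any compact set of parameters $(\tau_0,\sigma_0,\delta,w)$ on which
\be\label{region}
\im\tau_0>0\,,\qquad\im\sigma_0>0\,,\qquad\im(\tau_0\sigma_0)>0\,,\qquad\delta_I>0\,,\qquad w_I>0\,.
\ee
The third inequality says that $\re\cF>0$ at small $\ve$. The precise statement of our main result is as follows.

\medskip\noindent
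\emph{There exist $\ve_0,c,C>0$, depending only on $\cK$, such that \eqref{main} holds on $\cK$ for all $0<\ve\leq\ve_0$ and all $N\geq1$, with the error term bounded by $Ce^{-cN/\ve}$.}
\medskip

The other branch considered in \cite{BCSZZ}, with $\sum_I\Delta_I=\tau+\sigma+1$, follows from the reflection $(\tau,\sigma,\Delta_I)\to(-\bar\tau,-\bar\sigma,-\bar\Delta_I)$, which conjugates the index.

Below, $c$ and $C$ denote positive constants independent of $N$ and $\ve$, whose values may change from line to line. We will fix two small numbers, first $\alpha$ and then $\vt$, and choose $\ve_0$ last. A constant $C$ that multiplies $\vt$ or the integer $k$ of Section~\ref{sec:center} does not depend on $\vt$. We abbreviate
\be
r=\frac\sigma\tau\,,\qquad\lambda=-i\tau\sigma\,,\qquad\mu=\ve^2\re\frac1\lambda>0\,,\qquad\chi=e^{\cF-\frac{\pi i}{12}(r+1/r)}\,,
\ee
and take principal square roots. Until the last step of Section~\ref{sec:largeN} we assume that $r\notin\bR$ and that
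\be\label{dio}
|jr-l|\geq\frac{c}{|j|+|l|}\qquad\text{for all }(j,l)\in\bZ^2\setminus\{0\}\,.
\ee
The other constants may depend on the one in \eqref{dio}, but not otherwise on $\im r$. The condition is automatic on compact sets that avoid real $r$.

\subsection{The two-body building block}

For $\omega\in\{\tau,\sigma\}$, put $r_\tau=r$ and $r_\sigma=1/r$, and define the transformed fugacities
\be
P_\omega=e^{-2\pi i/\omega}\,,\qquad T_\omega=e^{2\pi ir_\omega}\,,\qquad Y_{I,\omega}=e^{2\pi i\Delta_I/\omega}\,.
\ee
They obey $\prod_IY_{I,\omega}=P_\omega T_\omega$. Both $P_\omega$ and $Y_{I,\omega}$ are $\cO(e^{-c/\ve})$, while $T_\omega^{\pm1}$ is bounded.

For $\im r>0$, the modular identity of Felder and Varchenko \cite{FV} reads
\be
\Gamma(z)=e^{-\pi i\cQ(z)}\,\Gamma\Big(\frac z\tau;-\frac1\tau,\frac\sigma\tau\Big)\,\Gamma\Big(-\frac{z+1}\sigma;-\frac1\sigma,-\frac\tau\sigma\Big)\,,
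\ee
where $\cQ(z)=\big[4\hat z^3-(\tau^2+\sigma^2+1)\hat z\big]/(12\tau\sigma)$ and $\hat z=z-\frac12(\tau+\sigma-1)$. If $\re z$ stays in a compact subset of $(-1,0)$ and $\im z=\cO(\ve)$, we can expand the logarithms of the two products:
\be
\log\Gamma(z)=-\pi i\cQ(z)+\sum_\omega\sum_{\ell\geq1}\frac{e^{2\pi i\ell z/\omega}-(P_\omega T_\omega)^\ell e^{-2\pi i\ell z/\omega}}{\ell\,(1-P_\omega^\ell)(1-T_\omega^\ell)}\,.
\ee
This expression is symmetric in $\tau,\sigma$, so it holds for $\im r<0$ as well. The polynomial parts combine as
\be
\sum_{I,\pm}\cQ(\Delta_I\pm u)=\frac{2\Delta_1\Delta_2\Delta_3-(\tau+\sigma-1)u^2}{\tau\sigma}+\frac16\Big(3+r+\frac1r-\tau-\sigma-\frac1\tau-\frac1\sigma\Big)\,.
\ee
For the vector multiplet we use $1/\big(\Gamma(u)\Gamma(-u)\big)=\theta_0(u;\tau)\theta_0(-u;\sigma)$, with $\theta_0(u;\tau)=(e^{2\pi iu};p)_\infty(pe^{-2\pi iu};p)_\infty$, and the classical transformations
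\be
\begin{aligned}
\theta_0(u;\omega)&=2\sin\frac{\pi u}\omega\;e^{-\pi i\left[\frac{u^2}\omega-u+\frac16\left(\omega+\frac1\omega\right)\right]}\prod_\pm\big(P_\omega e^{\pm2\pi iu/\omega};P_\omega\big)_\infty\,,\\
(e^{2\pi i\omega};e^{2\pi i\omega})_\infty&=(-i\omega)^{-1/2}\,e^{-\frac{\pi i}{12}\left(\omega+\frac1\omega\right)}(P_\omega;P_\omega)_\infty\,.
\end{aligned}
\ee
Collecting the factors, for real $|u|\leq\frac12\min_I\delta_I$ we find the exact expressions
\be\label{block}
W(u)=4i\,\chi^2\,e^{-\pi u^2/\lambda}\,\sin\frac{\pi u}\tau\,\sin\frac{\pi u}\sigma\;e^{f(u)}\,,\qquad\kappa=\lambda^{-1/2}\chi\,e^{f(0)/2}\,.
\ee
Here $f(u)=2\sum_{\omega,\ell}f_{\omega,\ell}\cos(2\pi\ell u/\omega)$, with coefficients determined by
\be\label{fdef}
1-\ell\,(1-T_\omega^\ell)\,f_{\omega,\ell}=\frac{\prod_I(1-Y_{I,\omega}^\ell)}{1-P_\omega^\ell}\,.
\ee

Condition \eqref{dio} gives $|1-T_\omega^\ell|\geq c/\ell$. Hence there is a constant $c_0>0$ such that
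\be\label{fbound}
2\ell\,|f_{\omega,\ell}|\leq e^{-\beta\ell}\,,\qquad\beta=c_0/\ve\,.
\ee
We now fix $\alpha>0$, independent of $\ve$, such that $\alpha\leq\frac14\min_I\delta_I$ and $4\pi\alpha/|\omega|\leq\beta/10$ on $\cK$. Then $f$ is holomorphic and bounded in the disk $|u|\leq3\alpha$.

Away from the origin we only need an inequality. We show in Appendix~\ref{app:W} that, for real $u$,
\be\label{Wbound}
|W(u)|\leq|e^{2\cF}|\exp\Big(-\frac{\pi\mu}{\ve^2}V(u)+\frac C\ve\Big)\,,\qquad V(u)\geq\min\big(\|u\|,\alpha\big)^2\,,
\ee
where $\|u\|$ is the distance to $\bZ$ and $V$ is a periodic Lipschitz function. It is the Cardy-like potential of \cite{Honda,Ardehali}.

\subsection{The center of the eigenvalue distribution}\label{sec:center}

By \eqref{Wbound}, most eigenvalues gather in a short arc. We fix its position with a Faddeev-Popov factor, chosen so that the integration domain remains a product of intervals.

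Let $\psi$ be the continuous function on $\bR/\bZ$ that equals $x$ on $[-\alpha,\alpha]$ and is linear on $[\alpha,1-\alpha]$. Its slope on the second interval is $-\gamma$, with $\gamma=2\alpha/(1-2\alpha)\leq1$. Given the eigenvalues and a point $\xi\in\bR/\bZ$, define
\be
\Phi(\xi)=\sum_i\psi(u_i-\xi)\,,\qquad k(\xi)=\#\big\{i:\|u_i-\xi\|>\alpha\big\}\,,
\ee
so that $-\Phi'=N-(1+\gamma)k$ almost everywhere. For $0<\vt\leq1/6$, set
\be
\Theta(u)=\lambda^{-1/2}\int_{k(\xi)\leq\vt N}d\xi\;\big(-\Phi'(\xi)\big)\,e^{-\pi\Phi(\xi)^2/\lambda}\,.
\ee
We always have $|\Theta|\leq CN/\ve$. To see that $\Theta$ can be inserted in \eqref{integral}, we distinguish two cases.

Suppose first that all but at most $\vt N$ eigenvalues lie within $\alpha/4$ of some point $\xi_0$. The domain of the $\xi$ integral then contains $|\xi-\xi_0|\leq3\alpha/4$ and is contained in $|\xi-\xi_0|\leq5\alpha/4$. For $3\alpha/4\leq\pm(\xi-\xi_0)\leq5\alpha/4$ we have
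\be
\mp\Phi(\xi)\geq(1-\vt)N\alpha/2-\vt N\alpha\geq N\alpha/4\,.
\ee
On the inner interval we substitute $t=\Phi(\xi)$ and use $\int_\bR e^{-\pi t^2/\lambda}dt=\lambda^{1/2}$. This gives $\Theta=1+\cO(e^{-cN^2/\ve^2})$.

In the remaining case, every eigenvalue is farther than $\alpha/4$ from more than $\vt N$ others. Hence $\sum_{i<j}V(u_{ij})\geq\vt\alpha^2N^2/32$.

In both cases \eqref{Wbound} bounds $|1-\Theta|\,|\kappa^N\prod W|$ by $|e^{N^2\cF}|\,e^{CN^2/\ve-cN^2/\ve^2}$. We therefore insert $\Theta$, exchange the integrals and translate $\xi$ to zero. The result is
\be\label{sectors}
\kappa\,\cI_N=\sum_{0\leq k\leq\vt N}Z_k+\cO\Big(|e^{N^2\cF}|\,e^{-cN^2/\ve^2}\Big)\,,
\ee
where, with $n=N-k$ and $\Psi=\sum_j\psi(v_j)$,
\begin{multline}\label{Zk}
Z_k=\frac{\kappa^N(n-\gamma k)}{\lambda^{1/2}\,n!\,k!}\int_{[\alpha,1-\alpha]^k}\!d^kv\int_{[-\alpha,\alpha]^n}\!d^nu\;e^{-\pi(\sum_iu_i+\Psi)^2/\lambda}\\
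\times\prod_{i<j}W(u_{ij})\prod_{i,j}W(u_i-v_j)\prod_{i<j}W(v_{ij})\,.
\end{multline}
We call the $v_j$ outliers. The central estimate of the paper, proven in Appendix~\ref{app:outliers} for small enough $\vt$, is
\be\label{outliers}
|Z_k|\leq|e^{N^2\cF}|\,e^{-ckN/\ve^2}\qquad\text{for }1\leq k\leq\vt N\,.
\ee
It remains to compute $Z_0$.

\subsection{The sector without outliers}\label{sec:Z0}

We set up the computation for any number $n$ of variables, since the appendix needs that case. Let $\rho_i=\frac{n+1}2-i$. For $a\in\rho+\bZ^n$ and $z_{\omega,j}=e^{2\pi iu_j/\omega}$, define
\be
A_a(z_\omega)=\det\big(e^{2\pi ia_iu_j/\omega}\big)\,,\qquad E_\omega=\exp\sum_{\ell\geq1}f_{\omega,\ell}\sum_{i,j}\Big(\frac{z_{\omega,i}}{z_{\omega,j}}\Big)^\ell\,.
\ee
Since $A_\rho(z_\omega)=\prod_{i<j}2i\sin(\pi u_{ij}/\omega)$, equation \eqref{block} gives, on $[-\alpha,\alpha]^n$,
\be\label{core}
\kappa^n\,e^{-\pi(\sum_iu_i)^2/\lambda}\prod_{i<j}W(u_{ij})=\frac{(-i)^{n(n-1)/2}\chi^{n^2}}{\lambda^{n/2}}\prod_ie^{-\pi nu_i^2/\lambda}\prod_\omega A_\rho(z_\omega)E_\omega\,.
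\ee

Assign degree $\ell$ to $f_{\omega,\ell}$, and let $E_\omega^{(D)}$ be the part of $E_\omega$ of degree $D$. For each $n$, the sum over $D$ converges uniformly on the integration domain. Expand
\be\label{expand}
A_\rho\,E_\omega^{(D)}=\sum_{a_1>\dots>a_n}c_\omega^{(D)}(a)\,A_a\,.
\ee
We show in Appendix~\ref{app:alt} that the vectors $a$ which appear, and their coefficients, satisfy
\be\label{coeffs}
\sum_ia_i=0\,,\qquad\sum_i|a_i-\rho_i|\leq2D\,,\qquad\sum_a\big|c^{(D)}_\omega(a)\big|\leq(4e^{-\beta})^D\,.
\ee
These bounds do not depend on $n$. They imply that, for a real function $\phi$ with Lipschitz constant at most $\beta/10$ on an interval containing all the $a_i$ and $\rho_i$,
\be\label{lip}
\sum_a\big|c^{(D)}_\omega(a)\big|\,\exp\sum_i\big[\phi(a_i)-\phi(\rho_i)\big]\leq e^{-\beta D/2}\,.
\ee

Multiply \eqref{core} by $\prod_ih(u_i)/n!$, for some function $h$, and integrate. By Andr\'eief's identity the result is $(-i)^{n(n-1)/2}\chi^{n^2}\sum_{D,D'}\cJ_{DD'}[h]$, where
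\be\label{Jdef}
\begin{aligned}
\cJ_{DD'}[h]&=\sum_{a,b}c_\tau^{(D)}(a)\,c_\sigma^{(D')}(b)\,\det\big(M_{a_ib_j}\big)\,,\\
M_{st}&=\lambda^{-1/2}\int_{-\alpha}^\alpha dx\;h(x)\,e^{-\pi nx^2/\lambda+2\pi ix(s/\tau+t/\sigma)}\,.
\end{aligned}
\ee
The natural size of $\cJ_{DD'}$ is set by
\be
e_n=\exp\Big[\frac{\pi i}n\Big(r+\frac1r\Big)\sum_i\rho_i^2\Big]\,,\qquad\chi^{n^2}e_n=e^{n^2\cF-\frac{\pi i}{12}(r+1/r)}\,.
\ee

For $Z_0$ we need $n=N$ and $h=1$. Appendix~\ref{app:det} gives $|\cJ_{DD'}[1]|\leq|e_N|\,C^Ne^{-\beta(D+D')/2}$. Thus the terms in which $D$ or $D'$ exceeds
\be
D_*=\vt N/\ve
\ee
add up to $\cO(|e_N|e^{-cN/\ve^2})$.

In the other terms $|a_i|,|b_j|\leq2D_*$, and we extend the integral in $M_{st}$ to the real line. On the added tails the integrand is at most $\exp[-(\pi\mu x^2-C\vt|x|)N/\ve^2]$. Moreover $|e^{-\pi i(rs^2+t^2/r)/N}|\leq e^{C\vt^2N/\ve^2}$. For small $\vt$ we obtain
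\be\label{DFT}
M_{st}=e^{\pi irs^2/N}\,e^{\pi it^2/(rN)}\Big[N^{-1/2}e^{2\pi ist/N}+\cO\big(e^{-cN/\ve^2}\big)\Big]\,.
\ee
The first two factors come out of the determinant. The matrix $N^{-1/2}e^{2\pi ia_ib_j/N}$ has rows of unit length. By multilinearity and Hadamard's inequality, the error in \eqref{DFT} changes its determinant by $\cO(e^{-cN/\ve^2})$. The functions $\re(\pi ir_\omega s^2/N)$ have slope at most $C\vt/\ve\leq\beta/10$ for $|s|\leq2D_*$. Hence, by \eqref{lip}, these errors also add up to $\cO(|e_N|e^{-cN/\ve^2})$.

If two of the $a_i$ are congruent modulo $N$, the corresponding rows of $e^{2\pi ia_ib_j/N}$ are proportional. The same holds for $b$ and the columns. The surviving terms therefore have, after reordering, $a=\rho+Nm$ and $b=\rho+Nm'$, where $m,m'\in\bZ^N$ have zero sum. The shifts multiply rows and columns by the signs $(-1)^{(N-1)m_i}$ and $(-1)^{(N-1)m'_j}$, whose product is one. Thus the determinant is always
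\be
\det\big(N^{-1/2}e^{2\pi i\rho_i\rho_j/N}\big)=N^{-N/2}\prod_{i<j}2i\sin\frac{\pi(j-i)}N=i^{N(N-1)/2}\,.
\ee
The sums over $a$ and $b$ now decouple. Extend $c_\omega^{(D)}$ antisymmetrically to unordered vectors, and define the finite sums
\be\label{Bdef}
B_\omega^{(D)}=\sum_{m\in\bZ^N,\;\sum m_i=0}c_\omega^{(D)}(\rho+Nm)\;T_\omega^{\,\rho\cdot m+Nm\cdot m/2}\,.
\ee
By \eqref{lip}, $|B_\omega^{(D)}|\leq e^{-\beta D/2}$ for $D\leq D_*$. Combining the above with \eqref{sectors} and \eqref{outliers}, we arrive at
\be\label{factor}
\boxed{\;\cI_N=\frac{N\,e^{N^2\cF-\frac{\pi i}{12}(r+1/r)}}{\kappa\,\lambda^{1/2}}\bigg[\Big(\sum_{D\leq D_*}B_\tau^{(D)}\Big)\Big(\sum_{D\leq D_*}B_\sigma^{(D)}\Big)+\cO\big(e^{-cN/\ve^2}\big)\bigg]\;}
\ee
for all $N\geq1$ and $\ve\leq\ve_0$.

\subsection{The two factors and the large $N$ limit}\label{sec:largeN}

To identify the factors in \eqref{factor}, we drop the label $\omega$ and treat $f_\ell$ and $T$ as formal variables. The Macdonald identity of type $A_{N-1}$ \cite{Mac} is
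\be
\sum_{\sum m_i=0}T^{\rho\cdot m+Nm\cdot m/2}A_{\rho+Nm}(z)=A_\rho(z)\,(T;T)_\infty^{N-1}\prod_{i\neq j}(Tz_i/z_j;T)_\infty\,.
\ee
The coefficient $c^{(D)}(a)$ is the constant term of $A_\rho(z)E^{(D)}A_a(z^{-1})/N!$. Weyl's integration formula then gives
\be\label{blockindex}
\sum_DB^{(D)}=\frac1{(T;T)_\infty}\int_{\mathrm U(N)}\!dg\,\exp\sum_\ell\Big[f_\ell-\frac{T^\ell}{\ell(1-T^\ell)}\Big]|\Tr g^\ell|^2\,.
\ee
By \eqref{fdef}, the square bracket is $\iota_\ell/\ell$ with $(p,q,y_I)$ replaced by $(P,T,Y_I)$. So each factor in \eqref{factor} is the $\mathrm U(N)$ index at the transformed fugacities, divided by $(T;T)_\infty$ and truncated in the degree $D$. Each $B^{(D)}$ is a polynomial in $T$, so the truncated series makes sense also for the factor with $|T|>1$. Related factorizations of superconformal indices are studied in \cite{JLLL}.

At low degree the factors do not depend on $N$. The moments of the Haar measure satisfy \cite{DS}
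\be\label{moments}
\int_{\mathrm U(N)}dg\,\prod_\ell|\Tr g^\ell|^{2k_\ell}\leq\prod_\ell\ell^{k_\ell}k_\ell!\,,\qquad\text{with equality if }\sum_\ell\ell k_\ell\leq N\,.
\ee
Indeed, by Frobenius' formula the left-hand side is a sum of squared symmetric group characters over diagrams with at most $N$ rows, and the right-hand side is the sum over all diagrams. If we use the right-hand side for every moment, \eqref{blockindex} becomes
\be\label{stable}
\frac1{(T;T)_\infty}\prod_\ell\Big[1-\ell f_\ell+\frac{T^\ell}{1-T^\ell}\Big]^{-1}=\prod_\ell\big[1-\ell(1-T^\ell)f_\ell\big]^{-1}\,.
\ee
Thus \eqref{blockindex} and \eqref{stable} have the same terms of degree $D$ in $f$ and degree $j$ in $T$ whenever $D+j\leq N$. In \eqref{stable} only $j\leq D$ occurs. In \eqref{Bdef}, for $D\leq N$, equation \eqref{coeffs} gives
\be
j=\frac1{2N}\sum_i(a_i^2-\rho_i^2)\leq\frac{2D(N-1)+2D^2}{2N}\leq2D\,.
\ee
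Hence the parts of degree $D$ agree exactly, as polynomials, for $D\leq N/3$.

We now restore the values of $f_\ell$ and $T$. The terms with $N/3<D\leq D_*$ in \eqref{factor} sum to $\cO(e^{-cN/\ve})$. The same is true of the terms with $D>N/3$ in \eqref{stable}, because $|\ell(1-T^\ell)f_\ell|\leq e^{-\beta\ell/2}$ and $D$ has at most $2^D$ partitions. Using \eqref{fdef},
\be
\sum_{D\leq D_*}B_\omega^{(D)}=\prod_\ell\frac{1-P_\omega^\ell}{\prod_I(1-Y_{I,\omega}^\ell)}+\cO\big(e^{-cN/\ve}\big)\,.
\ee
The product is close to one, so the error is also a relative error. This proves \eqref{main} under the assumption \eqref{dio}.

Finally we remove that assumption. Around a real value of $r$, draw a small rectangle whose vertical sides have quadratic irrational real parts, and on which \eqref{region} still holds. By Liouville's inequality, \eqref{dio} holds uniformly on its boundary. The quantity $\cI_N/(N\cG e^{N^2\cF})-1$ is therefore bounded by $Ce^{-cN/\ve}$ on the boundary, including the two real points by continuity. At fixed $\tau,\delta,w$ it is holomorphic in $r$, because \eqref{G} is holomorphic and non-zero. The maximum principle extends the bound to the interior. Finitely many neighborhoods, of this kind or avoiding real $r$, cover $\cK$. This completes the proof of \eqref{main}.

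Let us compare with known results. By \eqref{block}, $\cG=e^{-\cF}\big[1+\cO(e^{-c/\ve})\big]$, so at fixed $N$ we recover the Cardy-like formula of \cite{GHLP,AH}. At $\tau=\sigma$ the prefactor in \eqref{G} is $e^{\pi i/12}/(\kappa\tau)$, in agreement with Eqn.~(1.7) of \cite{Mamroud}. For rational $r$, the total of all the terms of the Bethe Ansatz expansion must obey \eqref{main}. Wherever the larger terms of \cite{AMNW} occur in our region, they therefore cancel in the sum.

We note that a version of \eqref{main} for quivers would have to take a different form. In the conifold theory, a shift of the baryonic chemical potential by $1/N$ is undone by the center of one gauge group. A locally uniform limit of $N^{-2}\log|\cI_N|$ thus cannot depend on the real part of that potential, whereas the single contribution computed in \cite{BCSZZ} does.

\section{The coefficients of the index and the entropy}\label{sec:entropy}

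Let $X=(\tau,\sigma,\Delta_1,\Delta_2)$ and $\mathbf n=(J_1+Q_3,\,J_2+Q_3,\,Q_1-Q_3,\,Q_2-Q_3)\in\bZ^4$. The coefficients of \eqref{trace} are
\be\label{fourier}
d_N(\mathbf n)=\int_{(\bR/\bZ)^4}d^4(\re X)\;\cI_N(X)\,e^{-2\pi i\,\mathbf n\cdot X}\,.
\ee
We are free to choose the imaginary parts, and we take
\be
\im\tau=\ve t_1\,,\qquad\im\sigma=\ve t_2\,,\qquad\im\Delta_I=\ve w_I(t_1+t_2)\,.
\ee
Here $(t,w)$ ranges over any relatively compact open subset of $\{t_i>0,\ w_I>0,\ \sum_Iw_I=1\}$. In this section $\ve$ is small and fixed, while $N\to\infty$.

\subsection{The inverse Laplace transform}

In the part of the torus described by \eqref{param}, let $\varphi_1=\arg\tau$ and $\varphi_2=\arg\sigma$. Then
\be\label{ReF}
\ve^2\re\cF=\pi\mu\,\delta_1\delta_2\delta_3+\cO(\ve)\,,\qquad\mu=\frac{\sin\varphi_1\sin\varphi_2\sin(\varphi_1+\varphi_2)}{t_1t_2}\,,
\ee
locally uniformly in $(\varphi,\delta)$, together with derivatives. The logarithm of the leading term has negative definite Hessian in the region \eqref{region}. The maximum is at $\varphi_i=\pi/3$, $\delta_I=1/3$, where the leading term equals
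\be
F_0=\frac{\pi\sqrt3}{72\,t_1t_2}\,.
\ee
Fix a small closed neighborhood $\cU$ of this point in the variables $(\varphi,\delta)$. For small $\ve$, the function $\re\cF$ has a unique maximum $X_*$ on $\cU$, which is interior and non-degenerate. Let $\overline\cU$ be the image of $\cU$ under $X\to-\overline X$. We prove in Appendix~\ref{app:B} that
\be\label{minor}
|\kappa\,\cI_N|\leq e^{N^2(F_0-c)/\ve^2}\qquad\text{outside }\cU\cup\overline\cU\,.
\ee
The rest of the torus is therefore exponentially negligible in $N^2$.

At $X_*$ the derivatives of $\re\cF$ along the torus vanish, so the vector
\be
\nu=\frac1{2\pi i}\,\partial_X\cF(X_*)
\ee
is real. The Hessian $\cF''$ with respect to $X$ has negative definite real part at $X_*$, hence it is invertible. Since $2\pi i\,d\nu=\cF''dX_*$, the map $\im X\mapsto\nu$ has injective differential. Its image $\cC_\ve\subset\bR^4$ is therefore open.

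Given charges with $\mathbf n/N^2\in\cC_\ve$, we choose $\im X$ so that $\nu=\mathbf n/N^2$, and insert \eqref{main} on $\cU$. The exponent in \eqref{fourier} then has a critical point $X_*$ on the contour, at which its real part has a strict non-degenerate maximum. Laplace's method applies without any deformation, and $\overline\cU$ contributes the complex conjugate. With $\cS_*=N^2\cF(X_*)-2\pi i\,\mathbf n\cdot X_*$, we obtain
\be\label{micro}
\boxed{\;d_N(\mathbf n)=\frac{8\pi^2}{N^3}\,\re\bigg[\frac{\cG(X_*)\,e^{\cS_*}}{\sqrt{\det(-\cF''(X_*))}}\bigg]+\cO\Big(\frac{|e^{\cS_*}|}{N^5}\Big)\;}
\ee
uniformly for $\mathbf n/N^2$ in compact subsets of $\cC_\ve$. The square root is the one defined by the Gaussian integral.

\subsection{Comparison with the black hole}

It remains to identify $\re\cS_*$, for which we follow the extremization in \cite{HHZ,CCMM}. The vector $\mathbf n$ determines the five charges up to the shift $(Q_I,J_i)\to(Q_I+s,J_i-s)$. The critical value of \eqref{HHZ} is $\cS=\cS_*+2\pi iQ_3$, so there is a unique real representative for which $\cS=\re\cS_*$. With a Lagrange multiplier $\Lambda$, the critical point equations are
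\be\label{crit}
Q_I+\Lambda=\frac{N^2\cF}{2\pi i\,\Delta_I}\,,\qquad J_1-\Lambda=-\frac{N^2\cF}{2\pi i\,\tau}\,,\qquad J_2-\Lambda=-\frac{N^2\cF}{2\pi i\,\sigma}\,.
\ee
They imply $\cS=-2\pi i\Lambda$ and
\be
\prod_I(Q_I+\Lambda)+\frac{N^2}2(J_1-\Lambda)(J_2-\Lambda)\equiv\Lambda^3+p_2\Lambda^2+p_1\Lambda+p_0=0\,.
\ee
For our representative $\Lambda$ is imaginary, and \eqref{crit} gives $\im\Lambda\simeq N^2\mu/(18\ve^2)>0$. Since the $p_j$ are real, it follows that $\Lambda^2=-p_1$ and $p_0=p_1p_2$. The second relation is the non-linear constraint on the charges of the BPS black holes. The first gives their Bekenstein-Hawking entropy in the form found in \cite{KL}:
\be
\re\cS_*=2\pi\sqrt{Q_1Q_2+Q_2Q_3+Q_3Q_1-\tfrac12N^2(J_1+J_2)}=S_{\rm BH}\,.
\ee
At leading order in $\ve$, the charges we cover are
\be
Q_I\simeq\frac{N^2}{36\,|\tau\sigma|}\,,\qquad J_1\simeq\frac{N^2}{54\,|\tau^2\sigma|}\,,\qquad J_2\simeq\frac{N^2}{54\,|\tau\sigma^2|}\,.
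\ee
These are large black holes, with any prescribed positive ratio $J_1/J_2\simeq t_2/t_1$ and with differences $Q_I-Q_J=\cO(N^2/\ve)$.

Formula \eqref{micro} oscillates, as was observed at finite $N$ in \cite{Murthy,ACKKN}, so a single coefficient can be small. However, increasing the third entry of $\mathbf n$ by one changes $\cS_*$ by $-2\pi i\Delta_1+\cO(N^{-2})$. This rotates the phase by approximately $2\pi/3$, so two such neighbors cannot both be small. We conclude that
\be
\log\max\Big\{|d_N(\mathbf n)|\,,\;\big|d_N\big(\mathbf n+(0,0,1,0)\big)\big|\Big\}=S_{\rm BH}-3\log N+\cO(1)\,.
\ee

\appendix

\section{Subleading effect of the discarded terms}\label{app:A}

Throughout this appendix $R=\max_\cK(|\tau_0|+|\sigma_0|)$, and $\cR$ is the rectangle $|\re x|\leq\alpha$, $|\im x|\leq R\ve$.

\subsection{A global bound on the building block}\label{app:W}

We need to bound $W$ in the strip $|\im u|\leq R\ve$, which contains poles. Fix an integer $m_0$ such that $m_0\im\tau_0$ and $m_0\im\sigma_0$ are at least $R+1$ on $\cK$. With $y_4=pq$, define
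\be
\Pi(u)=\prod_\pm\prod_{I=1}^4\;\prod_{0\leq j,k<m_0}\big(1-y_Ip^jq^ke^{\pm2\pi iu}\big)\,.
\ee
This cancels the denominators with $j,k<m_0$ in the infinite product for $W$. The corresponding numerators are finite in number and bounded in the strip. All the other factors combine into
\be\label{series}
\exp\bigg[-\sum_{\ell\geq1}\frac2\ell\cos(2\pi\ell u)\,(1-\iota_\ell)\,\Big(p^{\ell m_0}+q^{\ell m_0}-(pq)^{\ell m_0}\Big)\bigg]\,.
\ee
The series converges on a neighborhood of the strip, so $\Pi W$ is holomorphic there.

For $\ell\leq1/\ve$, the last parenthesis is $1+\cO(\ell\ve)$ and the cosine is $\cos(2\pi\ell\re u)+\cO(\ell\ve)$. Furthermore,
\be\label{iota}
1-\iota_\ell=-\frac{s_\ell}{2\pi^2\ell^2\lambda}+\cO\Big(\frac1{\ell\ve}\Big)\,,\qquad s_\ell=\sum_I\sin(2\pi\ell\delta_I)\,.
\ee
Thus the $\ell$-th term in the exponent of \eqref{series} is $s_\ell\cos(2\pi\ell\re u)/(\pi^2\ell^3\lambda)$ up to $\cO(1/\ell^2\ve)$. The same holds for $\ell>1/\ve$, where both expressions are separately $\cO(1/\ell^2\ve)$. We define $V$ on the real line by
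\be\label{Vdef}
2\delta_1\delta_2\delta_3-V(u)=\sum_{\ell\geq1}\frac{s_\ell\cos(2\pi\ell u)}{\pi^3\ell^3}=\frac13\sum_{I,\pm}B_3\big(\{\delta_I\pm u\}\big)\,,
\ee
where $B_3(x)=x(x-\frac12)(x-1)$ and $\{x\}$ is the fractional part. Summing over $\ell$ and using \eqref{ReF}, we find in the strip
\be\label{PiW}
|\Pi(u)W(u)|\leq|e^{2\cF}|\exp\Big(-\frac{\pi\mu}{\ve^2}V(\re u)+\frac C\ve\Big)\,.
\ee
For real $u$ each factor of $\Pi$ has modulus at least $c\ve$, which gives the first inequality in \eqref{Wbound}.

The function $V$ is even, periodic and $C^1$, with $V(0)=V'(0)=V'(\frac12)=0$. On $(0,\frac12)$,
\be
\tfrac12V''(u)=1-\#\{I:\delta_I<u\}+\#\{I:\delta_I>1-u\}\,.
\ee
Order the parameters as $\delta_1\leq\delta_2\leq\delta_3$. Then $V''\geq0$ for $u<\delta_2$ and $V''\leq0$ for $u>\delta_2$, hence $V'\geq0$ on $[0,\frac12]$. Since $V=u^2$ for $u\leq\delta_1$, the second inequality in \eqref{Wbound} follows.

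\subsection{The expansion in determinants}\label{app:alt}

Here we prove \eqref{coeffs}. Multiplying $A_a$ by $\sum_jz_j^{\pm\ell}$ gives a sum of terms in which one entry of $a$ is shifted by $\pm\ell$. In degree $D$, the upward shifts total $D$ and so do the downward ones. Sorting a vector does not increase its $\ell^1$ distance from the sorted vector $\rho$. This proves the first two statements.

It also shows that $a-\rho$, which is non-increasing, is described by two partitions of the same integer $j\leq D$. An integer $j\geq1$ has at most $2^{j-1}$ partitions, so at most $4^D$ vectors $a$ appear.

The ratios $A_a/A_\rho$ are orthonormal characters of $\mathrm U(n)$. Therefore $\big(\sum_a|c^{(D)}(a)|^2\big)^{1/2}$ is the norm of $E^{(D)}$ in $L^2(\mathrm U(n))$. Now $E^{(D)}$ is a sum of at most $2^D$ monomials $\prod_\ell(f_\ell|\Tr g^\ell|^2)^{k_\ell}/k_\ell!$ with $\sum_\ell\ell k_\ell=D$. By \eqref{moments} and \eqref{fbound}, each has norm at most
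\be
\prod_\ell|\ell f_\ell|^{k_\ell}\,\frac{\sqrt{(2k_\ell)!}}{k_\ell!}\leq\prod_\ell|2\ell f_\ell|^{k_\ell}\leq e^{-\beta D}\,.
\ee
The third statement follows from the Cauchy-Schwarz inequality.

\subsection{A bound on the determinants}\label{app:det}

Let $h$ be holomorphic on a neighborhood of $\cR$, with $|h(x)|\leq e^{\eta n|\re x|/\ve^2}$ on $\cR$ for some $0\leq\eta\leq\mu\alpha$. We claim that
\be\label{detbound}
\big|\cJ_{DD'}[h]\big|\leq|e_n|\,C^n\,\exp\Big[Cn^2\Big(\frac\eta\ve+\frac{\eta^2}{\ve^2}\Big)\Big]\,e^{-\beta(D+D')/2}\,.
\ee

We use a different contour for each entry $M_{st}$ in \eqref{Jdef}. Let $\tilde s,\tilde t$ be the points of $[-\frac n2,\frac n2]$ nearest to $s,t$. Put $x_0=(\tilde s\sigma+\tilde t\tau)/n$, so that $|x_0|\leq R\ve$. The exponent in $M_{st}$ equals
\be
-\frac{\pi n}\lambda(x-x_0)^2+\frac{\pi i}n\Big(r\tilde s^2+\frac{\tilde t^2}r+2\tilde s\tilde t\Big)+2\pi ix\Big(\frac{s-\tilde s}\tau+\frac{t-\tilde t}\sigma\Big)\,.
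\ee
On $\cR$ we have $|x|\leq2\alpha$. By our choice of $\alpha$, the real part of the last two terms is at most $\phi_\tau(s)+\phi_\sigma(t)$, where
\be
\phi_\omega(s)=\re\frac{\pi ir_\omega\tilde s^2}n+\frac\beta{10}|s-\tilde s|\,.
\ee
For small $\ve$ these functions have Lipschitz constant $\beta/10$ on $\bR$.

Move the contour to the line $\im x=\im x_0$, adding vertical segments at $\re x=\pm\alpha$. On the horizontal part $y=x-x_0$ is real, and the integral of $|h\,e^{-\pi n(x-x_0)^2/\lambda}|$ is at most
\be
\int_\bR dy\,\exp\Big[\frac n{\ve^2}\big(-\pi\mu y^2+\eta|y|+\eta R\ve\big)\Big]\leq\frac{C\ve}{\sqrt n}\,e^{Cn(\eta/\ve+\eta^2/\ve^2)}\,.
\ee
The vertical segments have length at most $R\ve$. On them the same integrand is at most $\exp[-(\pi-1)\mu\alpha^2n/\ve^2+Cn/\ve]\leq e^{-n}$. Since $|\lambda|^{-1/2}\leq C/\ve$, we obtain
\be
|M_{st}|\leq\frac C{\sqrt n}\,e^{Cn(\eta/\ve+\eta^2/\ve^2)}\,e^{\phi_\tau(s)+\phi_\sigma(t)}\,.
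\ee

We extract $e^{\phi_\tau(a_i)}$ from the rows and $e^{\phi_\sigma(b_j)}$ from the columns. Thanks to the factor $n^{-1/2}$, the remaining rows have length at most $Ce^{Cn(\eta/\ve+\eta^2/\ve^2)}$, and Hadamard's inequality bounds the determinant by the $n$-th power of this number. We then sum over $a,b$ with \eqref{lip}. Since $\exp\sum_i[\phi_\tau(\rho_i)+\phi_\sigma(\rho_i)]=|e_n|$, the result is \eqref{detbound}.

\subsection{The sectors with outliers}\label{app:outliers}

We now prove \eqref{outliers}. Fix $v_1,\dots,v_k$ in \eqref{Zk} and insert \eqref{core}. We cannot apply \eqref{detbound} directly, because $W(x-v_j)$ may have poles in $\cR$. We will cancel the poles using one of the Vandermonde determinants, at the price of $\cO(k)$ integration variables.

The function $\prod_j\Pi(x-v_j)$ is a product of $L=8m_0^2k$ factors $1-e^{\pm2\pi i(x-x_l)}$, where we can take $|\re x_l|\leq\frac12$ and $|\im x_l|\leq C\ve$. Define the monic polynomial
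\be
H(z)=\prod_{l=1}^L\big(z-e^{2\pi ix_l/\tau}\big)\,.
\ee
On $\cR$ we have $|e^{2\pi ix/\tau}-e^{2\pi ix_l/\tau}|\leq e^{C/\ve}|x-x_l|$ and $|1-e^{\pm2\pi i(x-x_l)}|\geq c|x-x_l|$. Hence $H(e^{2\pi ix/\tau})/\prod_j\Pi(x-v_j)$ is holomorphic on $\cR$ and bounded by $e^{Ck/\ve}$, uniformly in the $v_j$.

Take $\vt$ small enough that $n'=n-L\geq N/2$. A Vandermonde determinant is unchanged if we replace the monomials $1,z,\dots,z^{n-1}$ with $1,\dots,z^{L-1},H,zH,\dots,z^{n'-1}H$. The Laplace expansion along the first $L$ rows gives
\be\label{laplace}
A_\rho(z)=\sum_{|S|=L}\pm\,A_\rho(z_S)\,A_\rho(z_{S^c})\prod_{i\in S}z_i^{-n'/2}\prod_{i\notin S}z_i^{-L/2}H(z_i)\,.
\ee
Here $S$ runs over subsets of $\{1,\dots,n\}$, and each $A_\rho$ refers to the appropriate number of variables. We apply \eqref{laplace} to $A_\rho(z_\tau)$. The number of terms turns $1/n!$ into $1/(L!\,n'!)$.

In each term we keep the variables in $S$ fixed and real. The integral over the other $n'$ variables has the form \eqref{Jdef}, with $n$ replaced by $n'$ and
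\be
h(x)=e^{-\frac\pi\lambda(Lx^2+2\Psi x)-\frac{\pi iLx}\tau}\,H\big(e^{2\pi ix/\tau}\big)\prod_jW(x-v_j)\prod_{i\in S}2\sin\frac{\pi(x-u_i)}\sigma\,e^{f(x-u_i)}\,.
\ee
This function is holomorphic on $\cR$. To bound it we use \eqref{PiW} together with
\be
V(\re x-v_j)\geq\alpha^2-C|\re x|\,,\qquad|\Psi|\leq k\alpha\,,\qquad\re(x^2/\lambda)\geq-C\,.
\ee
The last product in $h$ and the factor $e^{-\pi iLx/\tau}$ are at most $e^{Ck/\ve}$. Therefore
\be
|h(x)|\leq|e^{2k\cF}|\,\exp\Big(-\frac{\pi\mu\alpha^2k}{\ve^2}+\frac{Ck}\ve\Big)\,\exp\frac{Ck|\re x|}{\ve^2}\qquad\text{on }\cR\,.
\ee
After extracting the constant factor, we can apply \eqref{detbound} with $\eta=Ck/n'\leq2C\vt$, which is below $\mu\alpha$ for small $\vt$. This gives
\be\label{inner}
\Big|\chi^{n'^2}\sum_{D,D'}\cJ_{DD'}[h]\Big|\leq\big|e^{(n'^2+2kn')\cF}\big|\,\exp\Big(-\frac{\pi\mu\alpha^2kn'}{\ve^2}+\frac{Ck^2}{\ve^2}+\frac{CkN}\ve\Big)\,.
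\ee

The other factors in $Z_k$ depend only on the $v_j$ and on the variables in $S$. We bound them by their absolute values, in three groups.
\begin{enumerate}
\item The Gaussian factor is $\exp\big\{-\frac\pi\lambda\big[\Psi^2+\sum_{i\in S}(nu_i^2+2\Psi u_i)\big]\big\}$. The square bracket is real and at least $\Psi^2(1-L/n)\geq0$, so the modulus is at most one.
\item The product $\chi^{n^2-n'^2}\kappa^k\prod_{i\in S,\,j}W(u_i-v_j)\prod_{i<j}W(v_{ij})$ is bounded, through \eqref{block} and \eqref{Wbound}, by $|e^{(n^2-n'^2+2kL+k^2)\cF}|\,e^{CkN/\ve}$.
\item There remain $\lambda^{-L/2}$, the sines and the factors $e^f$ among the variables in $S$, the powers $z_i^{-n'/2}$, and $(n-\gamma k)/(\lambda^{1/2}k!\,L!)$. Their product is at most $e^{CkN/\ve}$.
\end{enumerate}
The powers of $e^\cF$ add up to $N^2$, and the remaining integration domain has volume at most one. Hence
\be
|Z_k|\leq|e^{N^2\cF}|\,\exp\Big[-\frac{kN}{\ve^2}\Big(\frac{\pi\mu\alpha^2}2-C\vt-C\ve\Big)\Big]\,.
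\ee
Choosing first $\vt$ and then $\ve_0$ small proves \eqref{outliers}.

\section{The index away from the two saddle points}\label{app:B}

Here we prove \eqref{minor}, with the real parts of the chemical potentials arbitrary. The first form of \eqref{integral} gives $|\kappa\,\cI_N|\leq\sup_\varrho e^{N^2\Upsilon/\ve^2}$, where
\be\label{Ups}
\Upsilon=\ve^2\sum_{\ell\geq1}\frac{\re\iota_\ell}\ell\,|\varrho_\ell|^2
\ee
and $\varrho_\ell$ are the Fourier coefficients of a probability measure $\varrho$ on $\bR/\bZ$. The quantity $\Upsilon$ does not involve $N$. If \eqref{minor} failed for every $c$ and $\ve_0$, there would be a sequence of measures and of points outside $\cU\cup\overline\cU$, with $\ve\to0$ and $\liminf(\Upsilon-F_0)\geq0$. We show that this is impossible.

Pass to a subsequence along which $(t,w)$ and $\varrho$ converge, and along which $\|\ell\tau\|/\ve$ and $\|\ell\sigma\|/\ve$ converge in $[0,\infty]$ for every $\ell$. Since $|p|,|q|,|y_I|\leq e^{-c\ve}$, we have $\ve^2|\iota_\ell|\leq C/\ell^2$. The limit of \eqref{Ups} can thus be taken term by term.

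The $\ell$-th term tends to zero unless both limits are finite. If no such $\ell$ exists, then $\Upsilon\to0<F_0$. Otherwise these $\ell$ are the positive multiples of some integer $m$, because finiteness is preserved under sums and differences. Write $m\tau\equiv m\ve\tau_0$ and $m\sigma\equiv m\ve\sigma_0$ modulo one, with $\tau_0,\sigma_0$ bounded. Along a further subsequence $\tau_0,\sigma_0$ converge, and $y_I^m\to e^{-2\pi i\delta_I}$ with $\delta_I\in[0,1)$ and $\sum_I\delta_I\in\bZ$. As in \eqref{iota},
\be\label{limit}
\Upsilon\to\frac\mu{2\pi^2m^3}\sum_{j\geq1}\frac{s_j\,|\varrho_{mj}|^2}{j^3}\,.
\ee
Here $\mu$ is given by \eqref{ReF} in terms of the phases of $\tau_0,\sigma_0$. It can have either sign, and $\pi|\mu|/27\leq F_0$.

If some $\delta_I$ vanishes, then all $s_j$ vanish and so does the limit. Otherwise $\sum_I\delta_I$ equals $1$ or $2$. The reflection $X\to-\overline X$ exchanges these two cases, so we may assume $\sum_I\delta_I=1$.

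If $\mu<0$, we use $s_1=4\prod_I\sin\pi\delta_I>0$ and $|s_j|\leq3$. The limit is then at most
\be
\frac{3|\mu|}{2\pi^2}\big(\zeta(3)-1\big)<\frac{\pi|\mu|}{27}\leq F_0\,.
\ee
If $\mu\geq0$, then by \eqref{Vdef} the limit equals
\be
\frac{\pi\mu}{m^3}\bigg[\delta_1\delta_2\delta_3-\frac12\iint V\big(m(u-u')\big)\,d\varrho(u)\,d\varrho(u')\bigg]\leq\frac{\pi\mu\,\delta_1\delta_2\delta_3}{m^3}\leq F_0\,.
\ee
Equality requires $m=1$, $\varphi_i=\pi/3$ and $\delta_I=1/3$. In that case the sequence would eventually lie in $\cU$, contrary to our assumption. Thus the limit is always strictly below $F_0$, which proves \eqref{minor}.

\begin{thebibliography}{99}
\small
\bibitem{GR} J.~B. Gutowski and H.~S. Reall, ``Supersymmetric AdS$_5$ black holes,'' hep-th/0401042.
\bibitem{KLR} H.~K. Kunduri, J.~Lucietti and H.~S. Reall, ``Supersymmetric multi-charge AdS$_5$ black holes,'' hep-th/0601156.
\bibitem{Rom} C.~R\"omelsberger, ``Counting chiral primaries in $\cN=1$, $d=4$ superconformal field theories,'' hep-th/0510060.
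\bibitem{KMMR} J.~Kinney, J.~Maldacena, S.~Minwalla and S.~Raju, ``An index for 4 dimensional super conformal theories,'' hep-th/0510251.
\bibitem{CCMM} A.~Cabo-Bizet, D.~Cassani, D.~Martelli and S.~Murthy, ``Microscopic origin of the Bekenstein-Hawking entropy of supersymmetric AdS$_5$ black holes,'' arXiv:1810.11442.
\bibitem{CKKN} S.~Choi, J.~Kim, S.~Kim and J.~Nahmgoong, ``Large AdS black holes from QFT,'' arXiv:1810.12067.
\bibitem{BM} F.~Benini and E.~Milan, ``Black holes in 4D $\cN=4$ super-Yang-Mills field theory,'' Phys. Rev. X \textbf{10} (2020) 021037.
\bibitem{HHZ} S.~M. Hosseini, K.~Hristov and A.~Zaffaroni, ``An extremization principle for the entropy of rotating BPS black holes in AdS$_5$,'' arXiv:1705.05383.
\bibitem{BCSZZ} F.~Benini, E.~Colombo, S.~Soltani, A.~Zaffaroni and Z.~Zhang, ``Superconformal indices at large $N$ and the entropy of AdS$_5\times\mathrm{SE}_5$ black holes,'' arXiv:2005.12308.
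\bibitem{ABMM} O.~Aharony, F.~Benini, O.~Mamroud and E.~Milan, ``A gravity interpretation for the Bethe Ansatz expansion of the $\cN=4$ SYM index,'' arXiv:2104.13932.
\bibitem{Colombo} E.~Colombo, ``The large-$N$ limit of 4d superconformal indices for general BPS charges,'' arXiv:2110.01911.
\bibitem{CM} A.~Cabo-Bizet and S.~Murthy, ``Supersymmetric phases of 4d $\cN=4$ SYM at large $N$,'' arXiv:1909.09597.
\bibitem{CJKL} S.~Choi, S.~Jeong, S.~Kim and E.~Lee, ``Exact QFT duals of AdS black holes,'' arXiv:2111.10720.
\bibitem{Mamroud} O.~Mamroud, ``The SUSY index beyond the Cardy limit,'' arXiv:2212.11925.
\bibitem{EFK} A.~Eghrari, M.~Fazzi and K.~Krawczyk, ``Black hole entropy from the Bethe--Cardy map,'' arXiv:2612.35637.
\bibitem{AHL} A.~Arabi Ardehali, J.~Hong and J.~T. Liu, ``Asymptotic growth of the 4d $\cN=4$ index and partially deconfined phases,'' arXiv:1912.04169.
\bibitem{AMNW} O.~Aharony, O.~Mamroud, S.~Nowik and M.~Weissman, ``The Bethe Ansatz for the superconformal index with unequal angular momenta,'' arXiv:2402.03977.
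\bibitem{Honda} M.~Honda, ``Quantum black hole entropy from 4d supersymmetric Cardy formula,'' arXiv:1901.08091.
\bibitem{Ardehali} A.~Arabi Ardehali, ``Cardy-like asymptotics of the 4d $\cN=4$ index and AdS$_5$ blackholes,'' arXiv:1902.06619.
\bibitem{GHLP} A.~Gonz\'alez Lezcano, J.~Hong, J.~T. Liu and L.~A. Pando Zayas, ``Sub-leading structures in superconformal indices: subdominant saddles and logarithmic contributions,'' arXiv:2007.12604.
\bibitem{CK} D.~Cassani and Z.~Komargodski, ``EFT and the SUSY index on the 2nd sheet,'' arXiv:2104.01464.
\bibitem{AM} A.~Arabi Ardehali and S.~Murthy, ``The 4d superconformal index near roots of unity and 3d Chern-Simons theory,'' arXiv:2104.02051.
\bibitem{AH} A.~Arabi Ardehali and J.~Hong, ``Decomposition of BPS moduli spaces and asymptotics of supersymmetric partition functions,'' arXiv:2110.01538.
\bibitem{FV} G.~Felder and A.~Varchenko, ``The elliptic gamma function and $SL(3,\bZ)\ltimes\bZ^3$,'' Adv. Math. \textbf{156} (2000) 44.
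\bibitem{Mac} I.~G. Macdonald, ``Affine root systems and Dedekind's $\eta$-function,'' Invent. Math. \textbf{15} (1972) 91.
\bibitem{JLLL} V.~Jejjala, Y.~Lei, S.~van Leuven and W.~Li, ``Modular factorization of superconformal indices,'' arXiv:2210.17551.
\bibitem{DS} P.~Diaconis and M.~Shahshahani, ``On the eigenvalues of random matrices,'' J. Appl. Probab. \textbf{31A} (1994) 49.
\bibitem{KL} S.~Kim and K.~Lee, ``1/16-BPS black holes and giant gravitons in the AdS$_5\times S^5$ space,'' hep-th/0607085.
\bibitem{Murthy} S.~Murthy, ``The growth of the $\frac1{16}$-BPS index in 4d $\cN=4$ SYM,'' arXiv:2005.10843.
\bibitem{ACKKN} P.~Agarwal, S.~Choi, J.~Kim, S.~Kim and J.~Nahmgoong, ``AdS black holes and finite $N$ indices,'' arXiv:2005.11240.
\end{thebibliography}

\end{document}
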